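\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cdim}{\mathrm{Cdim}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\begin{center}
\LARGE\textbf{The set of canonical dimensions of an Iwasawa algebra}
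\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study which integers are canonical dimensions of modules for the mod $p$ Iwasawa algebra of a compact $p$-adic Lie group. When the Lie algebra is reductive over a finite extension $F$ of $\Qp$, we show that every canonical dimension lies in one of finitely many explicit intervals, indexed by the decomposition classes of the Lie algebra. For $SL_n(\OO_F)$ this gives the complete answer, for all $n$, $p$ and $F$: the canonical dimensions are exactly the codimensions of the closed subgroups. The first gap in this set is a Bernstein inequality, and the number of gaps tends to infinity with $n$. We deduce a stronger upper bound on the Krull dimension.
\end{abstract}

\section*{Introduction}

Consider a smooth admissible representation $V$ of a compact $p$-adic Lie group $G$ over a field $k$ of characteristic $p$. Its dual $M$ is finitely-generated over the Iwasawa algebra $kG$, and the basic measure of its size is the canonical dimension $c=\Cdim(M)$. By a result of Emerton and Pa\v{s}k\=unas \cite[Proposition 2.18]{EP}, the vectors of $V$ fixed by the $n$th congruence subgroup form a space of dimension comparable to $p^{nc}$.

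Which integers $c$ occur for a given group? Induction shows that the codimension of any closed subgroup occurs, and the difficulty is to exclude values. Timmins \cite[Theorem 1.1]{T} excluded $c=1$ when the Lie algebra of $G$ is split semisimple over a finite extension $F\neq\Qp$, extending work of Ardakov \cite{A} over $\Qp$. For forms of $SL_2$, Zhao \cite{Z}, building on Sorgdrager \cite{So}, proved that $c=[F:\Qp]$ for infinite-dimensional modules which satisfy a Casimir annihilation condition. With coefficients of characteristic zero, Ardakov and Wadsley \cite{AW} and Ardakov and Johansson \cite{AJ} bounded a non-zero canonical dimension from below in terms of the minimal coadjoint orbit.

In this article we answer the question completely for special linear groups, Theorem \ref{thm:sln}. For example, if $d=[F:\Qp]$, the canonical dimensions for $SL_{10}(\OO_F)$ are the integers in
\[ \{0\}\cup[9d,10d]\cup[16d,20d]\cup[21d,22d]\cup[23d,99d]. \]
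A lower bound of Bernstein type accounts only for the first of these gaps. The others come from Theorem \ref{thm:intervals}, which holds for all reductive Lie algebras. It attaches an adjoint orbit to a module, and bounds the canonical dimension from both sides in terms of that same orbit.

The orbit lives over the function field of the Fargues--Fontaine curve. From $M$ we construct a character of the Lie lattice of $G$, whose logarithm is a section $\xi$ of $\g\otimes\OO(1)$ on the curve. For the lower bound we count the conjugates of this character. This is in the spirit of Howe's orbit method \cite{H} and of Joseph's proof of Bernstein's inequality, with Witt vectors taking the place of orthogonality of characters. Passing to the subgroups $G^{p^n}$ is also central to \cite{AW} and \cite{So}. For the upper bound we count the parameters on which $\xi$ can depend. Our tool, Proposition \ref{prop:rigid}, is modelled on the Jacobian criterion of Fargues and Scholze \cite[\S IV.4]{FS}, although we prove it directly. Its application follows the idea of Ginzburg's proof that the global nilpotent cone is Lagrangian \cite{G}, and uses the extension of the Kirillov--Kostant form to a resolution of an orbit closure, as in \cite{Pa}. For another appearance of Higgs fields on the curve, see \cite{Fo}.

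Outside split type $A$ we do not determine the whole set of canonical dimensions. In particular, we do not decide whether the isolated values allowed by Corollary \ref{cor:simple} occur, except in the case settled there.

\section{Main results}\label{sec:main}

Throughout, $p$ is any prime, $k$ is any field of characteristic $p$, and $F$ is an extension of $\Qp$ of finite degree $d\geq1$. An $F$-Lie algebra is also regarded as a $\Qp$-Lie algebra, and $\mathcal{L}(G)$ denotes the $\Qp$-Lie algebra of $G$.

Let $\g$ be a reductive $F$-Lie algebra, and let $\mathbf{G}$ be the adjoint group of $\g\otimes_F\overline F$. Given $x\in\g\otimes_F\overline F$ with Jordan decomposition $x_s+x_n$, let $\mathfrak l$ be the centraliser of $x_s$, let $\z$ be the centre of $\mathfrak l$, and let $\z^\circ$ be the set of elements of $\z$ with centraliser exactly $\mathfrak l$. The \emph{decomposition class} of $x$ is $\DD=\mathbf{G}\cdot(\z^\circ+x_n)$, see \cite{BK}. The decomposition classes are finite in number. They correspond to the conjugacy classes of pairs formed by a Levi subalgebra and a nilpotent orbit in it. The stabiliser in $\mathbf G$ of this pair acts on $\z$ through a finite group $W_\DD$.

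\begin{definition}
Let $r(\DD)$ be half the common dimension of the orbits in $\DD$. Let $\delta(\DD)$ be the least sum of the degrees of a homogeneous system of parameters of $\overline F[\z]^{W_\DD}$.
\end{definition}

If $W_\DD$ is a reflection group, then $\delta(\DD)$ is the sum of its degrees. If $\g$ is semisimple, each nilpotent orbit is a class with $\delta=0$.

\begin{restatable}{theorem}{intervals}\label{thm:intervals}
Let $G$ be a compact $p$-adic Lie group such that $\mathcal{L}(G)$ is isomorphic to a reductive $F$-Lie algebra $\g$. For every non-zero finitely-generated $kG$-module $M$ there is a decomposition class $\DD$ of $\g$ with
\[ d\,r(\DD)\ \leq\ \Cdim(M)\ \leq\ d\big(r(\DD)+\delta(\DD)\big). \]
\end{restatable}

We do not assume that $\g$ is split. For $\mathfrak{sl}_n(F)$ the theorem is optimal. Given a partition $\lambda=(\lambda_1,\dots,\lambda_l)$ of $n$, put
\[ r(\lambda)=\sum_{i<j}\lambda_i\lambda_j,\qquad \delta(\lambda)=\#\{(i,j)\mid i\leq j,\ \lambda_i=\lambda_j\}-1. \]

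\begin{restatable}{theorem}{speciallinear}\label{thm:sln}
Let $G$ be a compact $p$-adic Lie group with $\mathcal{L}(G)\cong\mathfrak{sl}_n(F)$. The following are equivalent for an integer $c$.
\begin{enumerate}
\item[(i)] Some finitely-generated $kG$-module has canonical dimension $c$.
\item[(ii)] Some closed subgroup of $G$ has codimension $c$.
\item[(iii)] Some partition $\lambda$ of $n$ satisfies $d\,r(\lambda)\leq c\leq d(r(\lambda)+\delta(\lambda))$.
\end{enumerate}
\end{restatable}

The equivalence of (i) and (ii) extends to $\mathfrak{gl}_n(F)$, and to every split reductive $\g$ whose simple factors have type $A$. In the other types, Theorem \ref{thm:intervals} leaves at most three small positive values.

\begin{restatable}{corollary}{simpletypes}\label{cor:simple}
Suppose that $\mathcal{L}(G)$ is an absolutely simple $F$-Lie algebra, and let $m$ be as in the table. If $0<\Cdim(M)<dm$, then $\Cdim(M)=dr$ for one of the listed values of $r$.
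\[
\begin{array}{c|ccccccccc}
 & A_n & B_n & C_n & D_n\ (n\geq4) & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
m & n & 2n-1 & 2n-1 & 2n-2 & 5 & 15 & 16 & 27 & 57\\
r & \text{none} & 2n-2 & n & 2n-3 & 3,4 & 8,11,14 & 11 & 17,26 & 29,46,56
\end{array}
\]
For $\mathfrak{sp}_{2n}(F)$ with $n\geq2$ and $d$ odd, the value $dn$ does not occur, and the least positive canonical dimension is $d(2n-1)$.
\end{restatable}

The next result sharpens the bound $\dim G-1$ of \cite[Corollary 1.2]{T}. The sum appearing in it is asymptotic to $\frac23dn^{3/2}$ as $n\to\infty$.

\begin{restatable}{corollary}{krull}\label{cor:krull}
Suppose $\mathcal{L}(G)\cong\mathfrak{sl}_n(F)$. For $1\leq j<\sqrt n$, no canonical dimension lies strictly between $d(j-1)n$ and $dj(n-j)$. The Krull dimension of $kG$ is at most
\[ \dim G-\sum_{1\leq j<\sqrt n}\big(d(n-j^2)-1\big). \]
\end{restatable}

An admissible $p$-adic Banach representation has the same canonical dimension as its reduction modulo $p$, see \cite[\S3]{DPS}, and the modules of Lemma \ref{lem:induced} lift to characteristic zero. So Theorems \ref{thm:intervals} and \ref{thm:sln} hold for these representations too.

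The proof of Theorem \ref{thm:intervals} occupies Sections \ref{sec:limit} to \ref{sec:orbits}. The remaining results are deduced in Sections \ref{sec:sln} and \ref{sec:simple}.

\section{Canonical dimension}\label{sec:cdim}

For a non-zero finitely-generated $kG$-module $M$, one defines
\[ \Cdim(M)=\dim G-\min\{j\mid \mathrm{Ext}^j_{kG}(M,kG)\neq0\}. \]
This number is unchanged by restriction to an open normal subgroup and by induction from one \cite[Proposition 2.7]{T}. We may therefore assume that $G$ is uniform pro-$p$.

We use the following standard facts, see \cite[Chapters 4, 7, 9]{DDMS} and \cite[\S2]{T}. Write $G=\exp(L)$, where $L$ is a powerful $\Zp$-Lie algebra with basis $l_1,\dots,l_D$. Put $b_i=\exp(l_i)-1$, and let $J$ be the maximal ideal of $kG$. Then $J^i$ is the closed span of the monomials $b_1^{\alpha_1}\cdots b_D^{\alpha_D}$ of degree at least $i$, and $\gr kG$ is the polynomial ring on the symbols $\bar b_1,\dots,\bar b_D$. Filter $M$ by the submodules $J^iM$, and let $J(M)$ be the radical of the annihilator of $\gr M$. Then $c=\Cdim(M)$ is the Krull dimension of $\gr kG/J(M)$. In particular $c$ is unchanged by extension of $k$, and
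\begin{equation}\label{eq:hilbert}
\dim_k M/J^iM=O(i^c).
\end{equation}
The subgroups $G_n=\exp(p^nL)$ are normal, and $G_n-1\subseteq J^{p^n}$. By the Campbell--Hausdorff formula, $x\mapsto\exp(p^nx)$ induces a homomorphism from the additive group $L$ onto $G_n/G_{2n}$.

\begin{lemma}\label{lem:induced}
If $\mathcal{L}(G)$ has a $\Qp$-subalgebra $\mathfrak h$ of codimension $c$, then $G$ has a closed subgroup $H$ of codimension $c$, and $\Cdim(kG\otimes_{kH}k)=c$.
\end{lemma}
\begin{proof}
The lattice $\mathfrak h\cap L$ is saturated in $L$, hence powerful. Put $H=\exp(\mathfrak h\cap L)$, and choose the basis of $L$ so that $l_{c+1},\dots,l_D$ span $\mathfrak h\cap L$. Then $\gr(kG\otimes_{kH}k)=\gr kG/(\bar b_{c+1},\dots,\bar b_D)$.
\end{proof}

If $c=0$, Theorem \ref{thm:intervals} holds with $\DD$ the class of $0$. So until the end of Section \ref{sec:orbits} we assume that $G$ is uniform, that $k$ is algebraically closed, and that $M$ is a fixed module with $c=\Cdim(M)>0$.

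\section{The limit filtration}\label{sec:limit}

The groups $G_n$ are closer and closer to being abelian. We use this to transfer information about $M$ to a commutative ring.

Let $S$ be the Iwasawa algebra of the additive group $L$, and write $\ee(x)\in S$ for the group element $x\in L$. Thus $S=k[[Y_1,\dots,Y_D]]$ with $Y_i=\ee(l_i)-1$, and $G$ acts on $S$ through $\Ad$. Define a continuous additive map $S\to kG_n$, $f\mapsto f_n$, by
\[ \sum a_x\ee(x)\longmapsto\sum a_x^{p^n}\exp(p^nx). \]
It satisfies $(g\cdot f)_n=gf_ng^{-1}$, $(f^p)_n=f_{n+1}$ and $(Y_i)_n=b_i^{p^n}$. Its composite with $kG_n\to k[G_n/G_{2n}]$ is a ring homomorphism, so
\begin{equation}\label{eq:mult}
(ff')_n\equiv f_nf'_n \pmod{J^{p^{2n}}}.
\end{equation}
For $a\in kG$ and $f\in S$, set
\[ \deg_M(a)=\sup\{j\mid aJ^iM\subseteq J^{i+j}M\text{ for all }i\geq0\},\qquad w_n(f)=p^{-n}\deg_M(f_n). \]

\begin{lemma}\label{lem:w}
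The limit $w(f)=\lim_n w_n(f)$ exists in $[0,\infty]$, and has the following properties.
\begin{enumerate}
\item[(a)] $w(f)\geq\min(w_n(f),p^{n-1})$ for all $n$.
\item[(b)] $w(f+f')\geq\min(w(f),w(f'))$ and $w(ff')\geq w(f)+w(f')$.
\item[(c)] $w(f^p)=pw(f)$, $w(Y_i)\geq1$, and $w(g\cdot f)=w(f)$ for $g\in G$.
\item[(d)] If $Q$ is a homogeneous polynomial with $Q(\bar b)\notin J(M)$, then $w(Q(Y))=\deg Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:mult}, $f_{n+1}\equiv f_n^p$ modulo $J^{p^{2n}}$, so $w_{n+1}(f)\geq\min(w_n(f),p^{n-1})$. Hence the sequence $\min(w_n(f),p^{n-1})$ is non-decreasing. This gives the existence of the limit, and (a). The function $\deg_M$ satisfies the inequalities in (b) and is invariant under conjugation, so (b) and (c) follow from the identities above. In (d), once $p^n>\deg Q$, the element $Q(Y)_n$ has degree $p^n\deg Q$ and symbol $Q(\bar b)^{p^n}$. This symbol does not annihilate $\gr M$, so $w_n(Q(Y))=\deg Q$.
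\end{proof}

\begin{proposition}\label{prop:growth}
The ideals $\mathfrak a_T=\{f\in S\mid w(f)\geq T\}$ satisfy $\dim_kS/\mathfrak a_T=O(T^{2c})$ as $T\to\infty$.
\end{proposition}
\begin{proof}
Let $q=p^n$ be large and $V=M/J^{q^2}M$. By \eqref{eq:mult}, $V$ is an $S$-module via $f\mapsto f_n$. This twists the action of $k$ by an automorphism, which does not affect dimensions.

We first show that $fV=0$ implies $w(f)\geq p^{n-1}$. Let $J_n$ be the maximal ideal of $kG_n$, so that $J_n\subseteq J^q$ and $J_nkG=kGJ_n$. Given $i\geq0$, put $l=\max(0,\lfloor i/q\rfloor-D)$. Since each $b_j^q$ lies in $J_n$, the monomial description of $J^i$ gives $J^iM\subseteq J_n^lM$. Since $G_n/G_{2n}$ is abelian, $[f_n,J_n]\subseteq J^{q^2}$. Moving $f_n$ past $l$ factors, we obtain
\[ f_nJ^iM\subseteq J_n^lf_nM+J^{(l-1)q+q^2}M\subseteq J^{i+q^2-(D+2)q}M. \]
Thus $w_n(f)\geq q-D-2\geq p^{n-1}$, and Lemma \ref{lem:w}(a) applies.

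Next we use a maximal rank argument, as in \cite{Fl}. Choose $v\in V$ with $\dim Sv$ maximal, and let $I$ be its annihilator. We claim that $IV\subseteq Sv$. Let $f^{(1)}v,\dots,f^{(m)}v$ be a basis of $Sv$, and suppose that $fu\notin Sv$ with $f\in I$ and $u\in V$. For all but finitely many $a\in k^\times$, the $m+1$ vectors $f^{(j)}(v+au)$ and $f(v+au)=afu$ are linearly independent. This contradicts the choice of $v$, proving the claim.

As $S$ is commutative, it follows that $I^2V=0$. So $f^pV=0$ for every $f\in I$, and then $w(f)\geq p^{n-2}$. By \eqref{eq:hilbert},
\[ \dim S/\mathfrak a_{p^{n-2}}\leq\dim S/I\leq\dim V=O(p^{2nc}).\qedhere \]
\end{proof}

We now replace $w$ by a valuation. Call a field \emph{geometric} if it is an algebraically closed extension of $k$, complete for a non-trivial real valuation $v$ which is trivial on $k$. For a subfield $E$ of a geometric field, let $E\{y_1,\dots,y_m\}$ be the smallest closed, algebraically closed subfield containing $E$ and the $y_i$.

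\begin{proposition}\label{prop:chi}
There are a geometric field $C$ whose value group is countable and contains $1$, a non-zero element $y_0\in\m_C$, and a continuous $k$-algebra homomorphism $\chi:S\to\OO_C$, such that:
\begin{enumerate}
\item[(a)] $v(\chi(f))\geq w(f)$ for all $f\in S$;
\item[(b)] if $\chi(S)\subseteq k\{y_0,y_1,\dots,y_m\}$ with $y_i\in C$, then $m\geq c$.
\end{enumerate}
\end{proposition}
\begin{proof}
After renumbering, $\bar b_1,\dots,\bar b_c$ are algebraically independent modulo $J(M)$. Let $U$ be the multiplicative set of non-zero homogeneous polynomials in $Y_1,\dots,Y_c$. By Lemma \ref{lem:w}, $w$ is a pseudovaluation which equals the degree on $U$. Bergman's theorem \cite{B} states that a pseudovaluation on a commutative ring which is additive on a multiplicative set is bounded above by a valuation, with values in $\mathbb R\cup\{\infty\}$, which agrees with it on that set. Let $v\geq w$ be such a valuation. Let $C'$ be the completed algebraic closure of the fraction field of $S/v^{-1}(\infty)$, and $\chi$ the natural map. Since $v(Y_i)\geq1$, the map $\chi$ is continuous and $C'=k\{\chi(Y_1),\dots,\chi(Y_D)\}$.

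For a valued extension $E$ of $k$, let $\tau(E)$ be the transcendence degree of its residue field over $k$ plus the rational rank of its value group. This is monotone in $E$ and is unchanged by completion and by algebraic extension. By Abhyankar's inequality, it grows by at most one when an element is adjoined. Now $v(Y_1)=1$, and the residues of $\chi(Y_i)/\chi(Y_1)$ for $2\leq i\leq c$ are algebraically independent. So $c\leq\tau(C')\leq D$, and the value group of $C'$ is countable.

Adjoin a variable $y_0$, give it a positive value outside this group, and let $C$ be the completed algebraic closure of $C'(y_0)$. Then $\tau(C)\geq c+1$. In the situation of (b) we have $C=k\{y_0,\dots,y_m\}$, so $\tau(C)\leq m+1$.
\end{proof}

We abbreviate $\chi(\ee(x))$ to $\chi(x)$. This is a continuous character $L\to1+\m_C$.

\section{The Fargues--Fontaine curve}\label{sec:curve}

Let $C$ be any geometric field and $0\neq\varpi\in\m_C$. For $\beta>0$, the ring $B^b=W(\OO_C)[1/p,1/[\varpi]]$ carries the valuation
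\[ v_\beta\Big(\sum_m[a_m]p^m\Big)=\min_m\big(v(a_m)+m\beta\big). \]
Let $B$ be the completion of $B^b$ for all the $v_\beta$. Put $P_m=P_m(C)=B^{\varphi=p^m}$ and $X_C=\mathrm{Proj}\bigoplus_{m\geq0}P_m$. These constructions are functorial in $C$. We need the following results of Fargues and Fontaine \cite[Chapters 4--6 and 8]{FF}. For the last, see also \cite{LB}.

\begin{theorem}\label{thm:FF}
\begin{enumerate}
\item[(a)] $X_C$ is an integral regular Noetherian scheme of dimension one, with ample line bundle $\OO(1)$. We have $H^0(\OO(m))=P_m$ and $P_0=\Qp$.
\item[(b)] The map $y\mapsto\log[y]$ is a continuous isomorphism of groups $1+\m_C\to P_1$. For $m\geq1$, every non-zero element of $P_m$ is a product of $m$ elements of $P_1$, uniquely up to order and scalars in $\Qp^\times$.
\item[(c)] Each non-zero $t\in P_1$ has a single, simple, zero, and this identifies $(P_1\setminus0)/\Qp^\times$ with the set of closed points. Closed points have degree one and algebraically closed residue field, and $P_1$ surjects onto the fibre of $\OO(1)$ at each of them.
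\item[(d)] Every vector bundle is a direct sum of the stable bundles $\OO(\mu)$ of slope $\mu\in\mathbb Q$. We have $H^0(\OO(\mu))=0$ for $\mu<0$, and $H^1(\OO)=0$. Line bundles on $X_C\otimes_{\Qp}F$ are classified by their degree.
\item[(e)] Each $v_\beta$ defines the topology of $P_m$ and makes it a $\Qp$-Banach space. The sections of a coherent subsheaf of $\OO(m)^N$ form a closed subspace of $P_m^N$.
\end{enumerate}
\end{theorem}

By (a), $\Qp$ is algebraically closed in the function field of $X_C$. By (d), a bundle whose generic fibre is spanned by global sections has non-negative slopes.

\begin{definition}
For $\chi$ as in Proposition \ref{prop:chi}, let $\xi:\mathcal{L}(G)\to P_1(C)$ be the $\Qp$-linear map with $\xi(x)=\log[\chi(x)]$ for $x\in L$. Let $\rho$ be the rank of the alternating matrix $\big(\xi([l_i,l_j])\big)_{i,j}$ over the domain $\bigoplus_mP_m$.
\end{definition}

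\section{The lower bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
We have $\rho\leq2c$.
\end{theorem}

The idea is that every $G$-conjugate of $\chi$ nearly vanishes on $\mathfrak a_T$, while about $T^\rho$ of these conjugates can be separated using denominators of valuation at most $T$.

\begin{proof}
Assume $\rho>0$. Fix $\varpi\in C$ with $v(\varpi)=1$, and choose $\beta>0$ outside the value group of $C$. Then each non-zero element of $B^b$ has a unique term $[a_m]p^m$ of least valuation. So the completion $\mathbb B$ of $B^b$ for $v_\beta$ is a complete valued field. It contains $\Qp$ and each $P_m$.

\emph{Step 1: coordinates on the orbit.} Choose $x_1,\dots,x_\rho,x'_1,\dots,x'_\rho\in L$ such that $\det\xi([x_i,x_j'])\neq0$. For $s\in\Zp^\rho$, put $g_s=\exp(\sum s_ix_i)$ and
\[ \eta_j(s)=\chi\big(\Ad(g_s)x_j'-x_j'\big)\in1+\m_C,\qquad z_j(s)=[\eta_j(s)]-1\in W(\OO_C). \]
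The continuous homomorphism $[\chi]:L\to\mathbb B^\times$ has logarithm $\xi$, so it equals $\exp\circ\,\xi$ near $0$. Hence, near $s=0$, the map $z=(z_j)$ is given by convergent power series over $\mathbb B$, with zero constant term and invertible linear part $(\xi([x_i,x_j']))$. By the inverse function theorem there are series $\Psi_i=\sum_{\alpha\neq0}\psi_{i,\alpha}Z^\alpha$ over $\mathbb B$ and a constant $\kappa>0$ such that, for all large integers $\nu$ and all $s\in p^\nu\Zp^\rho$,
\[ s_i=\Psi_i(z(s)),\qquad v_\beta(\psi_{i,\alpha})\geq-\kappa|\alpha|,\qquad v_\beta(z_j(s))\geq\nu\beta-\kappa. \]

\emph{Step 2: truncation.} Let $\nu$ be large and $N=\nu^2$. Let $\Sigma$ be a set of representatives for $p^\nu\Zp^\rho/p^N\Zp^\rho$. Consider the $W(\OO_C)$-module
\[ \mathfrak n=W(\m_C)[1/p]+p^NW(C)\subseteq W(C)[1/p]. \]
It contains every $\sum[a_m]p^m$ which has $v(a_m)>0$ for all $m<N$. In particular it contains every element of $B^b$ with $v_\beta>N\beta$.

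For $s\in\Sigma$, the terms of $\Psi_i(z(s))$ of degree above $2\nu$ have valuation greater than $N\beta$. Discard them, and approximate the remaining coefficients by elements of $B^b$, with errors of valuation greater than $N\beta$. From each new coefficient, delete the terms $[a]p^m$ with $m\geq N$ or $v(a)>0$. Since $z_j(s)\in W(\OO_C)$, the resulting polynomials $Q_i$ satisfy
\begin{equation}\label{eq:trunc}
Q_i(z(s))\equiv s_i\pmod{\mathfrak n}\qquad(s\in\Sigma).
\end{equation}
Each surviving term $[a]p^m$ has $m<N$, $v(a)\leq0$ and $v(a)+m\beta\geq-2\kappa\nu$. Therefore $[\varpi^A]p^hQ_i$ has coefficients in $W(\OO_C)$, where
\[ h=\lceil2\kappa\nu/\beta\rceil,\qquad A=\lceil2\kappa\nu+N\beta\rceil. \]

\emph{Step 3: interpolation.} Define $\mathrm{ev}:S\to\OO_C^\Sigma$ by $\mathrm{ev}(f)(s)=\chi(g_s\cdot f)$, and let $\mathcal A$ be the $\OO_C$-span of its image. This is a subalgebra of $\OO_C^\Sigma$ containing each $\eta_j$. So the function $[\varpi^A]p^hQ_i(z)$ lies in the subring $W(\mathcal A)$ of $W(\OO_C)^\Sigma$. Let $\pi_{i,m}:\Sigma\to C$ be the $m$th Witt coordinate of $p^hQ_i(z)$. Multiplication by $[\varpi^A]$ scales this coordinate by $\varpi^{Ap^m}$, so
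\[ \varpi^{Ap^m}\pi_{i,m}\in\mathcal A. \]
By \eqref{eq:trunc}, $p^hQ_i(z(s))-p^hs_i$ lies in $W(C)\cap p^h\mathfrak n=W(\m_C)+p^{N+h}W(C)$. So for $m<N+h$, the function $\pi_{i,m}$ takes values in $\OO_C$, and reduces modulo $\m_C$ to the $m$th Witt coordinate of $p^hs_i\in W(\mathbb F_p)$.

These reductions are $\mathbb F_p$-valued and separate the points of $\Sigma$. By Nakayama's lemma, $\OO_C^\Sigma$ is spanned by the monomials in the $\pi_{i,m}$, $m<N+h$, with all exponents at most $p-1$. Hence
\[ \varpi^T\OO_C^\Sigma\subseteq\mathcal A,\qquad\text{where }T=\rho Ap^{N+h}=p^{\nu^2+O(\nu)}. \]

\emph{Step 4: counting.} Since $w$ is $G$-invariant, Proposition \ref{prop:chi}(a) shows that $\mathrm{ev}(\mathfrak a_{T+1})\subseteq\varpi^{T+1}\OO_C^\Sigma$. Lift a basis of $S/\mathfrak a_{T+1}$ to $S$, and let $\mathcal A'$ be the $\OO_C$-span of its image under $\mathrm{ev}$. Then $\varpi^T\OO_C^\Sigma\subseteq\mathcal A'+\varpi^{T+1}\OO_C^\Sigma$, so $\mathcal A'$ has rank $|\Sigma|$. By Proposition \ref{prop:growth},
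\[ p^{\rho(\nu^2-\nu)}=|\Sigma|\leq\dim S/\mathfrak a_{T+1}\leq p^{2c\nu^2+O(\nu)}. \]
Now let $\nu\to\infty$.
\end{proof}

\section{A rigidity lemma}\label{sec:rigid}

By Proposition \ref{prop:chi}(b), we can bound $c$ from above by defining $\xi$ over a small field. In this section $C_0\subseteq C$ are arbitrary geometric fields, and $K_0\subseteq K$ are the function fields of $X_{C_0}$ and $X_C$. A section over $X_C$ of a bundle on $X_{C_0}$ is \emph{defined over} an intermediate geometric field $C_1$ if it is pulled back from $X_{C_1}$. A \emph{subbundle} is a saturated subsheaf.

\begin{lemma}\label{lem:move}
Let $C'\subseteq\Omega$ be geometric fields, $u\in\Omega\setminus C'$ and $\varepsilon>0$. Let $\Phi$ be a finite subset of $C'\{u\}$. For every $u'\in\Omega$ close enough to $u$, there is an isometric $C'$-embedding $\sigma:C'\{u\}\to\Omega$ with $\sigma(u)=u'$ and $|\sigma(a)-a|<\varepsilon$ for all $a\in\Phi$.
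\end{lemma}
\begin{proof}
If $|u'-u|$ is less than the distance from $u$ to $C'$, then $|u'-a|=|u-a|$ for all $a\in C'$. As $C'$ is algebraically closed, $u\mapsto u'$ defines an isometric embedding $\sigma$ of $C'(u)$, and so of its completion $E$. As $u'\to u$, these embeddings tend pointwise to the inclusion of $E$.

Approximate the elements of $\Phi$ to within $\varepsilon$ by elements of a finite separable extension $E(\theta)$. By continuity of roots, we can extend $\sigma$ to $E(\theta)$ so that $\sigma(\theta)\to\theta$ as $u'\to u$. Any further extension to the algebraic closure is isometric, because $E$ is complete. It therefore extends to $C'\{u\}$, and has the required property.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $\VV$ be a vector bundle on $X_{C_0}$, and $\mathcal Z$ a locally closed $K_0$-subvariety of its generic fibre. Let $s\in H^0(X_C,\VV)$ have generic value in $\mathcal Z(K)$. Let $\TT$ be the subbundle of $\VV$ over $X_C$ whose generic fibre is the tangent space of $\mathcal Z$ at $s$. If $\TT$ has non-negative slopes and degree $m$, then $s$ is defined over $C_0\{y_1,\dots,y_m\}$ for some $y_1,\dots,y_m\in C$.
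\end{proposition}
\begin{proof}
Embedding $\VV$ as a subbundle, we may assume that $\VV=\OO(n)^N$ with $n\geq1$. Write $s=(s_j)\in P_n(C)^N$. Clearing denominators in generators of the ideal of $\overline{\mathcal Z}$ gives a polynomial map $f:\OO(n)^N\to\OO(e)^l$, defined over $C_0$, with $f(s)=0$ and $\TT=\ker df_s$.

\emph{Step 1: choice of the parameters.} Take pairwise non-proportional $t_0,\dots,t_m\in P_1(C_0)$, and let $x_i$ be the zero of $t_i$. We construct subsheaves $\TT=\TT_0\supset\dots\supset\TT_m$, with $\TT_i$ of degree $m-i$ and with non-negative slopes. The sheaf $\TT_i$ will consist of the sections of $\TT_{i-1}$ whose $j_i$th coordinate vanishes at $x_i$, for some index $j_i$.

Let $\mathcal U\neq0$ be the sum of the summands of $\TT_{i-1}$ of positive slope. Near $x_i$ it is a subbundle of $\VV$, so we can choose a coordinate $j_i$ which is non-zero on its fibre at $x_i$. Then $\mathcal U'=\mathcal U\cap\TT_i$ has colength one in $\mathcal U$. A quotient bundle of $\mathcal U'$ of negative degree would give a non-zero quotient bundle of $\mathcal U$ of degree at most $0$, which is impossible. So $\mathcal U'$ has non-negative slopes. Since $\TT_i/\mathcal U'\cong\TT_{i-1}/\mathcal U$ is trivial, $\TT_i$ has non-negative slopes too.

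It follows that $\TT_m$ is a trivial bundle. It is the kernel of $df_s$ on the subsheaf $\VV'\subseteq\VV$ defined by the $m$ vanishing conditions. By Theorem \ref{thm:FF}(b) and (c), there are $y_i\in1+\m_C$ such that
\begin{equation}\label{eq:values}
s_{j_i}-t_0^{n-1}\log[y_i]\quad\text{vanishes at }x_i\qquad(1\leq i\leq m).
\end{equation}
We will show that $s$ is defined over $C_1=C_0\{y_1,\dots,y_m\}$.

\emph{Step 2: there are few nearby solutions.} Let $\Omega\supseteq C$ be a geometric field of cardinality greater than $2^{\aleph_0}$. Pull everything back along the flat map $X_\Omega\to X_C$, and consider the Banach space $E=H^0(X_\Omega,\VV')$. The kernel $E_0=H^0(\TT_m)$ of $df_s$ on $E$ is finite-dimensional over $\Qp$. Since $H^1(\TT_m)=0$, we have $df_s(E)=H^0(df_s(\VV'))$, which is closed in $P_e(\Omega)^l$.

Write $E=E_0\oplus E_1$ with $E_1$ closed. By the open mapping theorem there is $\gamma>0$ with $\|df_s(a)\|\geq\gamma\|a\|$ for all $a\in E_1$. As $f$ is polynomial, all $s',s''$ in a small enough neighbourhood $\mathcal N$ of $s$ in $s+E$ satisfy
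\[ \|f(s')-f(s'')-df_s(s'-s'')\|\leq\tfrac\gamma2\|s'-s''\|. \]
So two zeros of $f$ in $\mathcal N$ which differ by an element of $E_1$ are equal. Hence $f$ has at most $2^{\aleph_0}$ zeros in $\mathcal N$.

\emph{Step 3: conclusion.} Factor each non-zero $s_j$ into elements $\log[u]$, and list all the $u$ which appear as $u_1,\dots,u_q$. Suppose that they do not all lie in $C_1$. Take $i$ minimal such that $C_1\{u_1,\dots,u_i\}$ contains them all. Then $u_i\notin C'=C_1\{u_1,\dots,u_{i-1}\}$.

For each $u'$ in a small ball about $u_i$ in $\Omega$, Lemma \ref{lem:move} gives a $C'$-embedding $\sigma$ with $\sigma(u_i)=u'$ and with $\sigma(s)$ close to $s$. Since $\sigma$ fixes $C_1$, the section $\sigma(s)$ is a zero of $f$ and satisfies \eqref{eq:values}. So $\sigma(s)\in\mathcal N$ if the ball is small enough. By unique factorisation, each value of $\sigma(s)$ arises from at most $2^{\aleph_0}$ values of $u'$. But the ball has the same cardinality as $\Omega$, contradicting Step 2.
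\end{proof}

\begin{corollary}\label{cor:closed}
$K_0$ is algebraically closed in $K$.
\end{corollary}
\begin{proof}
Let $a\in K$ be algebraic over $K_0$. Its poles lie above finitely many closed points of $X_{C_0}$, so $ab\in P_n(C)$ for some $n$ and some non-zero $b\in P_n(C_0)$. Apply Proposition \ref{prop:rigid} to $ab$, taking for $\mathcal Z$ the finite \'etale scheme defined by its minimal polynomial. Here $\TT=0$, so $ab\in P_n(C_0)$.
\end{proof}

\section{Adjoint orbits}\label{sec:orbits}

Now let $\g$ be a reductive $F$-Lie algebra. Choose a non-degenerate invariant symmetric $F$-bilinear form on $\g$, and let $\langle\,,\rangle$ be its trace to $\Qp$. Using it, we view $\xi$ as an element of $\g\otimes_{\Qp}P_1(C)$. If $0\neq t\in P_1(C)$, then $\xi/t\in\g\otimes_{\Qp}K$, and $\rho$ is the rank over $K$ of $\mathrm{ad}(\xi/t)$.

In the next proposition and its proof, $\g$ is treated as a $\Qp$-Lie algebra, with adjoint group $\mathbf H$ over $\Qp$. Unadorned tensor products are over $\Qp$.

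\begin{proposition}\label{prop:fibre}
Let $C_0\subseteq C$ be a geometric subfield and $0\neq t\in P_1(C_0)$. Suppose that $\xi/t$ is conjugate under $\mathbf H(\overline K)$ to an element $\xi_0\in\g\otimes\overline{K_0}$. Then $\xi$ is defined over $C_0\{y_1,\dots,y_{\rho/2}\}$ for some $y_i\in C$.
\end{proposition}
\begin{proof}
By Corollary \ref{cor:closed}, $\Gal(\overline K/K)$ surjects onto $\Gal(\overline{K_0}/K_0)$. So the orbit $\mathbb O$ of $\xi_0$ is defined over $K_0$. The tangent bundle of $\mathbb O$ along $\xi$ can have degree greater than $\rho/2$, because $\xi$ can degenerate at closed points. We correct this by recording a parabolic subalgebra together with $\xi$.

\emph{Step 1: the parabolic.} Let $\mathfrak l$ be the centraliser of the semisimple part of $\xi_0$, and choose a parabolic subalgebra $\mathfrak l\oplus\mathfrak u$ with Levi factor $\mathfrak l$. Grade $\mathfrak l$ using an $\mathfrak{sl}_2$-triple through the nilpotent part of $\xi_0$, trivially if that part is zero. Then $\mathfrak p_0=\mathfrak l_{\geq0}\oplus\mathfrak u$ is parabolic. It is normalised by the centraliser of $\xi_0$ in $\mathbf H$, since the Jacobson--Morozov parabolic $\mathfrak l_{\geq0}$ does not depend on the triple. Also $[\xi_0,\mathfrak p_0]\subseteq\mathfrak l_{\geq2}\oplus\mathfrak u$ lies in the nilradical of $\mathfrak p_0$, so is orthogonal to $\mathfrak p_0$.

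Thus, over some finite extension $K_0'$ of $K_0$, there is an equivariant morphism $y\mapsto\mathfrak p(y)$ from $\mathbb O$ to the variety of conjugates of $\mathfrak p_0$, and
\begin{equation}\label{eq:isotropic}
\langle[y,\mathfrak p(y)],\mathfrak p(y)\rangle=0.
\end{equation}

\emph{Step 2: the enlarged section.} Let $X_0'$ be the normalisation of $X_{C_0}$ in $K_0'$, and $X'=X_0'\times_{X_{C_0}}X_C$. The morphism $X_C\to X_{C_0}$ is flat. Its closed fibres are reduced points by Theorem \ref{thm:FF}(c), and its generic fibre is regular. As the characteristic is zero, it is a regular morphism. Hence $X'$ is regular. It is finite and flat over $X_C$, with function field $K'=K_0'\otimes_{K_0}K$.

Let $\mathcal P\subseteq\g\otimes\OO_{X'}$ be the subbundle with generic fibre $\mathfrak p(\xi/t)$. All its fibres are parabolic subalgebras, because the conjugates of $\mathfrak p_0$ form a closed subvariety of the Grassmannian, defined over $\overline{\mathbb Q}_p$.

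Let $\mathcal B$ be the direct image of $\g\otimes\OO_{X_0'}$ on $X_{C_0}$. The direct image of $\mathcal P$ is a subbundle of $\mathcal B$ over $X_C$, of rank $h$ and determinant $\OO(-n)$, say. It has a Pl\"ucker vector $\pi$, a nowhere vanishing section of $(\bigwedge^h\mathcal B)(n)$. Put
\[ \VV=(\g\otimes\OO(1))\oplus\big({\textstyle\bigwedge^h}\mathcal B\big)(n),\qquad s=(\xi,\pi)\in H^0(X_C,\VV). \]
Trivialise $\OO(1)$ generically by $t$. Let $\mathcal Z$ be the $K_0$-variety of pairs consisting of a point $y\in\mathbb O$ and a Pl\"ucker vector of the restriction of scalars of $\mathfrak p(y)$. It is a single orbit of $\mathbf H\times\mathbb G_m$, and contains the generic value of $s$.

The bundle $\TT$ of Proposition \ref{prop:rigid} is therefore generically spanned by the global sections $(0,\pi)$ and $u\cdot s$ for $u\in\g$. So it has non-negative slopes, and it remains to prove that $\deg\TT\leq\rho/2$.

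\emph{Step 3: the degree.} As $\pi$ vanishes nowhere, $\overline\TT=\TT/\OO\cdot(0,\pi)$ is a vector bundle of the same degree as $\TT$. Its generic fibre is the tangent space of $\mathbb O$, of dimension $\rho$. This carries the non-degenerate Kirillov--Kostant form
\[ \omega(u\cdot s,u'\cdot s)=\langle[\xi,u],u'\rangle\qquad(u,u'\in\g\otimes K), \]
with values in the generic fibre of $\OO(1)$. We claim that $\omega$ has no poles on $\overline\TT$. Granting this, $\omega$ embeds $\overline\TT$ in $\overline\TT^{\vee}(1)$, so $\deg\overline\TT\leq\rho-\deg\overline\TT$, as required.

Let $x$ be a closed point of $X_C$, and $R$ the local ring of a point of $X'$ above it. Trivialise $\OO(1)$ near $x$. Write $\g_R=\g\otimes R$, and let $\mathfrak p\subseteq\g_R$ be the stalk of $\mathcal P$. An element of $\TT_x$ has the form $([u,\xi],\,u\cdot\pi+a\pi)$ with $u\in\g\otimes K$ and $a\in K$, both components being regular at $x$. In particular $[\xi,u]\in\g_R$.

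Expand the second component in a local basis of $\mathcal B$ adapted to $\mathcal P$. Its regularity shows that the map induced by $\mathrm{ad}\,u$ carries $\mathfrak p$ into $\g_R/\mathfrak p$. Parabolic subalgebras are self-normalising, so $\g_R/\mathfrak p\to\mathrm{Hom}_R(\mathfrak p,\g_R/\mathfrak p)$ is injective on the closed fibre, and has torsion-free cokernel. Therefore $u=u_0+u_1$ with $u_0\in\g_R$ and $u_1\in\mathfrak p\otimes_RK'$. It follows that $[\xi,u_1]\in\g_R$.

Decompose $u'=u_0'+u_1'$ in the same way for a second element of $\TT_x$. Then
\[ \langle[\xi,u],u'\rangle=\langle[\xi,u],u_0'\rangle-\langle u_0,[\xi,u_1']\rangle+\langle[\xi,u_1],u_1'\rangle. \]
The first two terms lie in $R$, and the last is zero by \eqref{eq:isotropic}. So the left side lies in $R\cap K=\OO_{X_C,x}$, which proves the claim.
\end{proof}

We can now combine the two bounds.

\intervals*
\begin{proof}
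Make the reductions of Section \ref{sec:cdim}. Take $C$, $y_0$ and $\chi$ from Proposition \ref{prop:chi}, and put $t=\log[1+y_0]$. Since $\Qp$ is algebraically closed in $K$, the ring $K_F=F\otimes_{\Qp}K$ is a field in which $F$ is algebraically closed. We have $\xi/t\in\g\otimes_{\Qp}K=\g\otimes_FK_F$. The list of decomposition classes is unchanged by extension of algebraically closed fields, so we may let $\DD$ be the class of $\xi/t$ over $\overline{K_F}$.

The rank of $\mathrm{ad}(\xi/t)$ over $K_F$ is $2r(\DD)$, so $\rho=2d\,r(\DD)$. The lower bound now follows from Theorem \ref{thm:lower}.

For the upper bound, use the notation of Section \ref{sec:main}. The element $\xi/t$ is conjugate to $z+x_n$, where $z\in\z^\circ(\overline{K_F})$ is unique up to $W_\DD$. The group $\Gal(\overline{K_F}/K_F)$ fixes $\xi/t$ and surjects onto $\Gal(\overline F/F)$. So each element of $\Gal(\overline F/F)$ sends the pair defining $\DD$ to a conjugate pair. Conjugating it back gives a semilinear automorphism of $\z$, well defined up to $W_\DD$. We obtain a graded semilinear Galois action on $\overline F[\z]^{W_\DD}$, for which evaluation at $z$ is equivariant.

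Among tuples of homogeneous elements of given degrees, being a system of parameters is a Zariski open condition. As $F$ is infinite, there is a Galois-invariant system of parameters $(f_i)$, of degrees $m_i$ with $\sum m_i=\delta(\DD)$. Then $f_i(z)\in K_F$.

Each $f_i$ is integral over the restrictions to $\z$ of the invariant polynomials of $\g$. So $f_i(z)$ is regular on $X_C\otimes F$ away from the zeros of $t$. Replacing $t$ by $t'$ multiplies $f_i(z)$ by $(t/t')^{m_i}$. Hence
\[ t^{m_i}f_i(z)\in H^0(X_C\otimes F,\OO(m_i))=F\otimes_{\Qp}P_{m_i}(C). \]
By Theorem \ref{thm:FF}(b), all these sections are defined over a field $C_0$ obtained from $k\{y_0\}$ by adjoining $\sum dm_i=d\,\delta(\DD)$ elements.

Now the $f_i(z)$ are algebraic over $K_0$, so $z$ is too. The components of $\xi/t$ at the various embeddings of $F$ are permuted transitively by $\Gal(\overline K/K)$, so each of them is conjugate to an element defined over $\overline{K_0}$. By Proposition \ref{prop:fibre}, $\xi$ is defined over a field obtained from $C_0$ by adjoining $d\,r(\DD)$ elements. This field contains the values of $\chi$, by Theorem \ref{thm:FF}(b). Proposition \ref{prop:chi}(b) gives $c\leq d\,\delta(\DD)+d\,r(\DD)$.
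\end{proof}

\section{Special linear groups}\label{sec:sln}

For integers $a\leq b$, let $I(a,b)$ be the set of integers in $[da,db]$. Let $E_n$ be the set of codimensions of $\Qp$-subalgebras of $\mathfrak{sl}_n(F)$. A solvable Lie algebra has subalgebras of every smaller dimension, so the Borel subalgebra gives
\begin{equation}\label{eq:borel}
I\big(\tbinom n2,\,n^2-1\big)\subseteq E_n.
\end{equation}
If $n=n'+n''$ with $n',n''\geq1$, we can pull back subalgebras from the Levi quotient $\mathfrak{sl}_{n'}(F)\times\mathfrak{sl}_{n''}(F)\times F$ of a maximal parabolic. This gives
\begin{equation}\label{eq:parabolic}
I(n'n'',\,n'n''+1)+E_{n'}+E_{n''}\subseteq E_n.
\end{equation}

\begin{lemma}\label{lem:large}
For all $n\geq1$, we have $I(\lfloor n^2/4\rfloor,\,n^2-1)\subseteq E_n$.
\end{lemma}
\begin{proof}
For $n\leq2$ this is \eqref{eq:borel}, so let $n\geq3$. By induction and \eqref{eq:parabolic}, using $0\in E_{n-j}$, the set $E_n$ contains
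\[ I_j=I\big(jn-\lceil3j^2/4\rceil,\ jn\big)\qquad(1\leq j<n). \]
The last of these reaches the range \eqref{eq:borel}. There is no gap between $I_{j-1}$ and $I_j$ if $\lceil3j^2/4\rceil\geq n$. For $j_0=\lfloor n/3\rfloor$, the range $I_{j_0}$ begins at or below $d\lfloor n^2/4\rfloor$, because $(n-j_0)(n-3j_0)\geq0$.

The inequality $\lceil3j^2/4\rceil\geq n$ holds for all $j>j_0$ when $n\geq10$, since then $(n+1)^2\geq12n$. By inspection it also holds for $n=3,6,7,9$. This proves the lemma unless $n=4,5$ or $8$. In these cases the inequality holds for $j>j_0+1$, and $I_{j_0+1}$ begins at $d(\lfloor n^2/4\rfloor+1)$. The remaining values are given by \eqref{eq:parabolic} with $n'=\lfloor n/2\rfloor$.
\end{proof}

\speciallinear*
\begin{proof}
By Lemma \ref{lem:induced}, (ii) is equivalent to $c\in E_n$, and implies (i).

Assume (i), and take $\DD$ from Theorem \ref{thm:intervals}. Let $x\in\DD$ have distinct eigenvalues $a_1,\dots,a_l$, and let $\mu^{(i)}$ be the transpose of the partition formed by the sizes of its Jordan blocks for $a_i$. Let $\lambda$ be the union of the $\mu^{(i)}$. The centraliser of $x$ in $\mathfrak{gl}_n$ has dimension $\sum\lambda_j^2$, so $r(\DD)=r(\lambda)$.

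The space $\z$ is the trace zero hyperplane in the space of tuples $(a_i)$, and $W_\DD$ permutes those indices $i$ which have equal $\mu^{(i)}$. The invariants are freely generated by the elementary symmetric functions of each such group of indices, with one generator of degree one omitted. Hence
\[ \delta(\DD)\leq\#\{(i,j)\mid i\leq j,\ \mu^{(i)}=\mu^{(j)}\}-1\leq\delta(\lambda), \]
where the second inequality follows on comparing largest parts. This proves (iii).

Finally we show that $I(r(\lambda),r(\lambda)+\delta(\lambda))\subseteq E_n$, by induction on $n$. If the parts of $\lambda$ are not all equal, write $\lambda=\lambda'\cup\lambda''$, where $\lambda'$ and $\lambda''$ are partitions of $n',n''\geq1$ with no part size in common. Then
\[ r(\lambda)=n'n''+r(\lambda')+r(\lambda''),\qquad\delta(\lambda)=1+\delta(\lambda')+\delta(\lambda''), \]
so \eqref{eq:parabolic} applies. If $\lambda=(n)$, the range is $\{0\}$. If $\lambda$ has $m\geq2$ equal parts, then $r(\lambda)=\frac12n^2(1-\frac1m)\geq n^2/4$. Every partition satisfies
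\begin{equation}\label{eq:top}
r(\lambda)+\delta(\lambda)\leq\tbinom n2+\tbinom{n+1}2-1=n^2-1,
\end{equation}
so Lemma \ref{lem:large} applies.
\end{proof}

A decomposition class of a product of reductive Lie algebras is a product of classes, on which $r$ is additive and $\delta$ is subadditive. An abelian factor $F$ contributes the range $I(0,1)$. So the same argument shows that (i) and (ii) are equivalent for any product of copies of $F$ and of algebras $\mathfrak{sl}_n(F)$, as stated in Section \ref{sec:main}.

\krull*
\begin{proof}
Note that $j\leq n/2$. Let $\lambda$ have largest part $n-i$. If $i\geq j$, then $\sum\lambda_a^2\leq(n-j)^2+j^2$, so $r(\lambda)\geq j(n-j)$. If $i<j$, the largest part occurs only once. Applying \eqref{eq:top} to the other parts gives $r(\lambda)+\delta(\lambda)\leq i(n-i)+i^2\leq(j-1)n$. So Theorem \ref{thm:sln} gives the stated gaps.

The gaps are disjoint, and the $j$th contains $d(n-j^2)-1$ integers. By \cite[Corollary 8.4]{T}, the Krull dimension of $kG$ is less than the number of canonical dimensions of its non-zero finitely-generated modules. The bound follows.
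\end{proof}

\section{Small canonical dimensions}\label{sec:simple}

\simpletypes*
\begin{proof}
The number $m$ is the least codimension of a proper parabolic subalgebra over $\overline F$. A non-nilpotent element has centraliser inside a proper Levi subalgebra, so its class has $r(\DD)\geq m$. Hence, if $0<\Cdim(M)<dm$, the class in Theorem \ref{thm:intervals} is a nilpotent orbit. Then $\delta(\DD)=0$ and $\Cdim(M)=d\,r(\DD)$. The listed values are the half-dimensions of the non-zero nilpotent orbits of dimension less than $2m$, see \cite[Chapters 6 and 8]{CM}.

Now let $\g=\mathfrak{sp}_{2n}(F)$ with $n\geq2$ and $d$ odd, and suppose that $\Cdim(M)=dn$. In the proof of Theorem \ref{thm:intervals}, $\xi/t$ must then lie in the minimal nilpotent orbit. Under $\g\cong\mathrm{Sym}^2(F^{2n})$, this orbit consists of the tensors of rank one. The corresponding line extends to a line subbundle $\mathcal M^{-1}\subseteq\OO^{2n}$ on $X_C\otimes F$. Hence
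\[ \xi=\theta\cdot u^2,\qquad u\in H^0(\mathcal M)^{2n},\quad\theta\in H^0(\mathcal M^{-2}(1)). \]
The bundle $\OO(1)$ has degree $d$ on $X_C\otimes F$. So $a=\deg\mathcal M$ satisfies $0\leq2a\leq d$, and in fact $2a\leq d-1$ because $d$ is odd.

By Theorem \ref{thm:FF}(d), $\mathcal M$ descends to $C_0=k\{y_0\}$. If a line bundle of degree $b$ on $X_C\otimes F$ has a non-zero section, then its direct image on $X_C$ has degree $b$, and is generically spanned by the $F$-multiples of that section. So Proposition \ref{prop:rigid} applies to $(u,\theta)$, with $\mathcal Z$ the whole generic fibre. It shows that $\xi$ is defined over a field obtained from $C_0$ by adjoining
\[ 2na+(d-2a)\leq(n-1)(d-1)+d<dn \]
elements. This contradicts Proposition \ref{prop:chi}(b).

Finally, the stabiliser of a line in $F^{2n}$ has codimension $d(2n-1)$ over $\Qp$, so this value occurs by Lemma \ref{lem:induced}.
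\end{proof}

\end{document}
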